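\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\cF{\mathcal{F}}
\def\bD{\mathbb{D}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\e{\varepsilon}
\def\SD{\mathbb{S}_{\mathbb{D}}}
\def\onu{\overline{\nu}}
\def\vol{{\rm vol}}

\begin{document}

\title{Bounded stable processes and stable L\'evy motion in the Skorokhod space: characterization of the spectral measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In this article, we determine which spectral measures produce a symmetric $\alpha$-stable process with bounded paths, and which ones produce an $\alpha$-stable L\'evy motion with values in the space $\bD$ of c\`adl\`ag functions on $[0,1]$. Both answers are given by a deterministic quantity, the value of a two-player game played on the spectral measure. For $1<\alpha<2$, this value is equivalent to the expected supremum of the process, up to constants depending only on $\alpha$. From it we derive explicit upper and lower bounds in terms of volumes of convex hulls. The same quantity characterizes the negligibility of the small summands in the stable limit theorem in $\bD$, and all polynomial rates slower than $n^{-1/2}$ in the uniform law of large numbers for bounded classes.
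\end{abstract}

\tableofcontents

\section{Introduction}

Stable laws describe the sums of many independent heavy-tailed observations. In $\bR^d$, a stable law of index $\alpha\in(0,2)$ is specified, up to a shift, by a finite measure on the unit sphere. This {\em spectral measure} records the directions of the extreme observations, and any finite measure can occur. When the observations are curves, this is no longer true for $\alpha\geq 1$. The spectral measure still determines the finite-dimensional distributions, but the many small jumps may add up to an unbounded path. One would like to decide whether this happens by looking at the spectral measure alone. For Gaussian processes, the corresponding question is answered in terms of the covariance by the majorizing measure theorem (see \cite{talagrand21}).

For stable processes, no condition on the distance induced by the increments can be both necessary and sufficient (see \cite{ST94,talagrand21}). Necessary conditions were found in \cite{marcus-pisier84,talagrand88}, and sufficient ones, for instance, in \cite{AGZ88,davydov-dombry12,basse-rosinski13}. The strongest general result is the theorem of Bednorz and Martynek \cite{bednorz-martynek22}, conjectured by Talagrand. It writes a bounded symmetric infinitely divisible process as the sum of a part controlled by chaining and a part dominated by a bounded {\em positive} infinitely divisible process. The size of the second part is again the supremum of a random process. The results of \cite{park-pham24,BMM} show that the event on which this supremum is large admits a small cover, by an argument which does not exhibit the cover. To our knowledge, no deterministic functional of the spectral measure has been shown to give the size of a general stable process.

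The goal of this article is to provide such a functional. Our starting point is the work of Balan and Saidani \cite{balan-saidani18} on stable L\'evy motion with values in the Skorokhod space $\bD=\bD([0,1])$, and on its approximation by partial sums. We will give necessary and sufficient conditions for: {\em (i)} the boundedness of a symmetric stable process; {\em (ii)} the existence of this L\'evy motion; and {\em (iii)} the negligibility hypothesis on which its approximation rests.

We need some notation. Let $I$ be a set. By a {\em L\'evy measure} we mean a $\sigma$-finite measure $\nu$ on $\bR^I$ (or on $\bD$, when $I=[0,1]$), with the $\sigma$-field generated by the projections, such that $\int (x(s)^2\wedge 1)\nu(dx)<\infty$ for all $s\in I$. The associated symmetric process is
\[
U^{\nu}(s)=\sum_i \sigma_i x_i(s), \quad s\in I,
\]
where $(x_i)$ are the points of a Poisson random measure of intensity $\nu$ and $(\sigma_i)$ are independent symmetric signs. Let $\nu_\alpha(dr)=\alpha r^{-\alpha-1}dr$ on $(0,\infty)$. We say that $\nu$ is {\em $\alpha$-stable with spectral measure $\Gamma$} if it is the image of $\nu_\alpha\times\Gamma$ under $(r,z)\mapsto rz$. Here $\Gamma$ is a $\sigma$-finite measure on the non-zero functions, with $\int|z(s)|^\alpha\Gamma(dz)<\infty$ for all $s$. Every symmetric $\alpha$-stable process with countable index set has the law of such a $U^\nu$ (see \cite{ST94}). We write $\|\cdot\|_\alpha$ for the (quasi-)norm of $L^\alpha(\Gamma)$.

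\begin{definition}
\label{def-value}
{\rm Let $\nu$ be a L\'evy measure. For $j\geq 1$ and a finite non-empty set $A\subset I$, we define by induction on the cardinality of $A$
\begin{equation}
\label{def-Lambda}
\Lambda_j(A,\nu)=\sup\big\{\theta+v;\ \theta>0,\ v\geq 0,\ \nu\big(E_j(A,\theta,v)\big)\geq j\big\},
\end{equation}
with $\sup\emptyset=0$. Here $E_j(A,\theta,v)$ is the set of functions $x$ for which there exist disjoint non-empty sets $B,C\subset A$ with
\[
\min_{s\in B}x(s)-\max_{s\in C}x(s)\geq\theta, \quad \Lambda_{j+1}(B,\nu)\geq v, \quad \Lambda_{j+1}(C,\nu)\geq v.
\]
We let $\Lambda_j(\nu)=\sup_A\Lambda_j(A,\nu)$, and we call $\Lambda(\nu)=\Lambda_1(\nu)$ the {\em splitting value} of $\nu$.}
\end{definition}

Suppose that $\nu$ is $\alpha$-stable, and let $h_v(z)$ be the largest $\theta$ with $z\in E_j(A,\theta,v)$, or $0$ if there is none. Then $\nu(E_j(A,\theta,v))=\theta^{-\alpha}\|h_v\|_\alpha^\alpha$, and \eqref{def-Lambda} becomes
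\begin{equation}
\label{stable-recursion}
\Lambda_j(A,\nu)=\sup\big\{v+j^{-1/\alpha}\|h_v\|_\alpha;\ v\geq 0,\ \|h_v\|_\alpha>0\big\}.
\end{equation}
This is the value of the following game, started at round $j$ from the set $A$.

\begin{quote}
In round $j$, the first player announces two measurable functions $l(z)\leq u(z)$ such that the sets $\{s\in A; z(s)\leq l(z)\}$ and $\{s\in A; z(s)\geq u(z)\}$ are both non-empty whenever $l(z)<u(z)$. He receives
\[
j^{-1/\alpha}\,\|u-l\|_{\alpha}.
\]
The second player picks a function $z$ with $l(z)<u(z)$, and replaces $A$ by one of these two sets. The game ends when no positive gain is possible.
\end{quote}

\noindent The game involves neither randomness nor cancellation. Our first main result says that it gives the size of the process.

\begin{theorem}
\label{main1}
Let $I$ be countable and let $\nu$ be $\alpha$-stable, with $\alpha\in(0,2)$.\\
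a) $U^\nu$ has bounded paths almost surely if and only if $\Lambda(\nu)<\infty$.\\
b) If $\alpha>1$, then
\[
\frac18\,\Lambda(\nu)\leq E\sup_{s\in I}U^\nu(s)\leq C_\alpha\,\Lambda(\nu).
\]
\end{theorem}

Next, we consider the space $\bD$, with supremum norm $\|\cdot\|$ and unit sphere $\SD$. Let $\nu$ be $\alpha$-stable, with a finite spectral measure $\Gamma$ on $\SD$. As in \cite{balan-saidani18}, a {\em $\bD$-valued $\alpha$-stable L\'evy motion} corresponding to $\nu$ is a family $\{Z(t)\}_{t\geq0}$ of random elements in $\bD$, with $Z(0)=0$ and with independent and stationary increments, such that
\begin{equation}
\label{ch-fn}
E\big(e^{i\langle u,Z(t)\rangle}\big)=\exp\left\{t\int_{\bD}\big(e^{i\langle u,x\rangle}-1-i\langle u,x\rangle\chi(x)\big)\nu(dx)\right\}
\end{equation}
for every finite linear combination $\langle u,x\rangle=\sum_k u_kx(s_k)$. Here $\chi=0$ if $\alpha<1$ and $\chi=1$ if $\alpha>1$. We also allow $\alpha=1$, with $\chi(x)=1_{\{\|x\|\leq1\}}$. Existence is decided by the same game, started late.

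\begin{theorem}
\label{main2}
Let $\alpha\in(0,2)$ and let $\Gamma$ be any finite measure on $\SD$. There exists a $\bD$-valued $\alpha$-stable L\'evy motion corresponding to $\nu$ if and only if
\begin{equation}
\label{cond-exist}
\lim_{k\to\infty}\Lambda_k(\nu)=0.
\end{equation}
In this case, it can be chosen such that $t\mapsto Z(t)$ is c\`adl\`ag for the norm $\|\cdot\|$.
\end{theorem}

\begin{remark}
{\rm Condition \eqref{cond-exist} is automatic if $\alpha<1$, because $\sum_j j^{-1/\alpha}<\infty$. For $\alpha>1$, Theorem 1.3 of \cite{balan-saidani18} asserts existence as soon as $\Gamma(\{z;z(s)=0\})=0$ for all $s$. This is not sufficient: see Example \ref{ex-counter}. Note also that every separable Banach space is isometric to a subspace of $C([0,1])$, and that our construction stays in this subspace. So Theorem \ref{main2} characterizes the spectral measures of stable laws on all separable Banach spaces.}
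\end{remark}

The splitting value is given by a recursion, not by a closed formula. It can however be estimated from both sides by explicit integrals. Let $K(z_1,\ldots,z_k)\subset\bR^k$ be the convex hull of $\{(z_1(s),\ldots,z_k(s));s\in I\}$, and
\[
V_k=\left(\int \big(\vol\, K(z_1,\ldots,z_k)\big)^{\alpha}\,\Gamma(dz_1)\ldots\Gamma(dz_k)\right)^{1/(\alpha k)}.
\]

\begin{theorem}
\label{main3}
Let $\alpha\in(1,2)$.\\
a) In the setting of Theorem \ref{main1},
\[
\frac16\,\sup_{k\geq1}k^{1-1/\alpha}V_k\leq E\sup_{s\in I}U^\nu(s)\leq C_\alpha\sum_{k\geq1}k^{-1/\alpha}V_k.
\]
b) In the setting of Theorem \ref{main2}, the L\'evy motion exists if $\sum_k k^{-1/\alpha}V_k<\infty$, and only if $\sup_k k^{1-1/\alpha}V_k<\infty$.
\end{theorem}

These two bounds differ in the same way as those of Sudakov and Dudley, and they identify the critical order $k^{1/\alpha-1}$ of $V_k$. They are a stable counterpart of the volume criterion of Milman and Pisier \cite{milman-pisier87} for Gaussian processes.

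We now come to the approximation by partial sums. Let $X,(X_i)_{i\geq1}$ be i.i.d. random elements in $\bD$. Suppose that for some $a_n\uparrow\infty$, $c>0$ and $\alpha\in(0,2)$,
\begin{equation}
\label{RV}
nP(\|X\|>a_n\e)\to c\,\e^{-\alpha} \quad \mbox{for all} \ \e>0.
\end{equation}
This holds if $X$ is regularly varying in $\bD$. For $\alpha>1$, the functional limit theorem of \cite{balan-saidani18} assumes that for all $\delta>0$ and $T>0$,
\begin{equation}
\label{AN}
\lim_{\e\downarrow0}\limsup_{n\to\infty}\max_{k\leq[nT]}P\left(\Big\|\sum_{i=1}^k\big(Y_i-E(Y_i)\big)\Big\|>\delta\right)=0,
\end{equation}
where $Y_i=a_n^{-1}X_i1_{\{\|X_i\|\leq a_n\e\}}$. The central limit theorem of \cite{roueff-soulier15} assumes the same for $k=n$. This is a hypothesis on the sums themselves. We convert it into a condition on the law of one summand.

\begin{theorem}
\label{main4}
Suppose that \eqref{RV} holds, and let $\mu_n=nP(X/a_n\in\cdot)$. Then \eqref{AN} holds for all $\delta,T>0$ if and only if
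\begin{equation}
\label{cond-approx}
\lim_{k\to\infty}\limsup_{n\to\infty}\Lambda_k(\mu_n)=0.
\end{equation}
\end{theorem}

All these results come from one estimate, valid for any L\'evy measure. For finite $A\subset I$, we let
\[
\omega_A(x)=\max_{s\in A}x(s)-\min_{s\in A}x(s), \quad S(A,\nu)=\frac12E\,\omega_A(U^\nu), \quad S(\nu)=\sup_AS(A,\nu).
\]

\begin{theorem}
\label{main5}
Let $\nu$ be a L\'evy measure and $A\subset I$ be finite.\\
a) $\Lambda_1(A,\nu)\leq 8S(A,\nu)$.\\
b) If $\beta>1/2$ and $\lambda>0$ are such that $\Lambda_1(A,p\nu)\leq\lambda p^\beta$ for all $p\in(0,1]$, then
\[
S(A,\nu)\leq C_\beta\lambda+\int_{\{\omega_A>\lambda\}}\omega_A\,d\nu.
\]
\end{theorem}

Part b) is the heart of the article. To prove it, we try to learn the location of the maximum of $U^\nu$ from the jumps, correcting one randomly chosen mistake at a time. The main point is that the corrections carry little information about the remaining jumps, the amount being bounded by the decrease of the value of the game (Lemma \ref{info}). The majorizing measure theorem and the results of \cite{bednorz-martynek22,park-pham24} are not used.

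Several ideas are borrowed. Definition \ref{def-value} is a measure-dependent variant of Littlestone's mistake trees \cite{littlestone88} (see \cite{AHKKV23} for real-valued gaps), and our predictor is modeled on his optimal algorithm. Random counterexamples appear in \cite{angluin-dohrn20}, and chaining with information in place of cardinality in \cite{AAV18,liu-zadik26}. Part a) uses the soft local times of \cite{popov-teixeira15}, and Lemma \ref{count} is the counting argument of \cite{mendelson-vershynin03}, which goes back to Pajor. That shattering governs growth faster than $\sqrt n$ is a theme of \cite{talagrand87,talagrand92}.

The plan is the following. Section \ref{section-value} collects elementary facts, and Theorem \ref{main5} is proved in Section \ref{section-estimate}. The other theorems are deduced in Sections \ref{section-construction}, \ref{section-volumes} and \ref{section-approximation}. Section \ref{section-examples} contains two examples, and the results quoted from the literature are stated in Appendix \ref{appendixA}. Constants such as $C_\alpha$ depend only on their subscripts, and may change from line to line.

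\section{Splitting values and Poisson sums}
\label{section-value}

In this section, we record the basic properties of $\Lambda$ and $S$. A pair $(\theta,v)$ which satisfies the constraints in \eqref{def-Lambda} is called {\em admissible}.

\subsection{The splitting value}

\begin{lemma}
\label{basic}
a) $\Lambda_j(A,\nu)$ is finite, non-decreasing in $A$ and $\nu$, and non-increasing in $j$. It is multiplied by $a>0$ if $\nu$ is replaced by its image under $x\mapsto ax$.\\
b) If $\nu=\nu'+\nu''$ and $\nu''$ has total mass at most $k$, then $\Lambda_{j+k}(A,\nu)\leq\Lambda_j(A,\nu')$.\\
c) If $\nu(\omega_A>b)<1$, then $\Lambda_1(A,\nu)\leq kb+\Lambda_{k+1}(A,\nu)$ for all $k\geq1$.\\
d) If $\nu$ is $\alpha$-stable, then $\Lambda_j(A,p\nu)=p^{1/\alpha}\Lambda_j(A,\nu)$ for $p>0$, and $\|\omega_A\|_\alpha\leq\Lambda_1(A,\nu)$.
\end{lemma}

\noindent{\bf Proof:} We begin with c). Since $E_j(A,\theta,v)\subset\{\omega_A\geq\theta\}$, an admissible pair has $\theta\leq b$. It also has $v\leq\Lambda_{j+1}(B,\nu)$ for a proper subset $B$ of $A$. Monotonicity in $A$ is clear from the definition, so $\Lambda_j(A,\nu)\leq b+\Lambda_{j+1}(A,\nu)$, and c) follows. Such a number $b$ always exists, which gives finiteness by induction on $|A|$. The rest of a) follows by the same induction.

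For b), the induction hypothesis shows that the set $E_{j+k}(A,\theta,v)$ formed with $\nu$ is contained in the set $E_j(A,\theta,v)$ formed with $\nu'$. If the former has $\nu$-measure at least $j+k$, then the latter has $\nu'$-measure at least $j$.

For d), note that $p\nu$ is the image of $\nu$ under $x\mapsto p^{1/\alpha}x$, and that $h_0=\omega_A$ in \eqref{stable-recursion}. $\Box$

\vspace{3mm}

If $\nu$ is a measure on $\bD$, we denote by $\nu^\e$ its restriction to $\{\|x\|\leq\e\}$. By Lemma \ref{basic},
\begin{equation}
\label{sandwich}
\Lambda(\nu^\e)\leq 2k\e+\Lambda_{k+1}(\nu) \ \ \mbox{for all} \ k, \qquad \Lambda_{k+1}(\nu)\leq\Lambda(\nu^\e) \ \ \mbox{if} \ k\geq\nu(\|x\|>\e).
\end{equation}

\subsection{Symmetric Poisson sums}

By symmetry, $S(A,\nu)=E\max_{s\in A}(U^\nu(s)-U^\nu(s_0))$ for any $s_0\in A$. Hence $S(\nu)=E\sup_sU^\nu(s)$ if $I$ is countable and the variables $U^\nu(s)$ are integrable. The function $\omega_A$ is a seminorm, and $U^{\nu+\nu'}$ has the law of $U^\nu\pm U^{\nu'}$ with independent terms. Therefore
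\begin{equation}
\label{S-add}
S(A,\nu)\leq S(A,\nu+\nu')\leq S(A,\nu)+S(A,\nu') \quad \mbox{and} \quad S(A,\nu)\leq\int\omega_A\,d\nu.
\end{equation}
If $\mu$ is a finite measure on $\bD$ (or on the bounded functions on a countable set), then by comparing $U^\mu$ with its value at one point, we get
\begin{equation}
\label{S-norm}
S(\mu)\leq E\|U^\mu\|\leq 2S(\mu)+\Big(\int\|x\|^2\mu(dx)\Big)^{1/2}.
\end{equation}

\section{Two-sided estimate: proof of Theorem \ref{main5}}
\label{section-estimate}

In this section, we prove Theorem \ref{main5}. We may assume that $I$ is finite and that the set in the statement is $I$ itself. We write $\omega=\omega_I$.

\subsection{The lower bound}
\label{subsection-lower}

In this subsection, we let the first player use an almost optimal strategy, and we draw the moves of the second player from a Poisson random measure. For later use, the game starts at an arbitrary round $k\geq1$.

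Fix $\eta>0$. For each $A\subset I$ and $k\leq j<k+|I|$ with $\Lambda_j(A,\nu)>0$, fix an admissible pair $(\theta,v)$ with $\theta+v>\Lambda_j(A,\nu)-\eta/|I|$. To each $x\in E_j(A,\theta,v)$ we attach the first pair $(B,C)$, in a fixed enumeration, which satisfies the conditions of Definition \ref{def-value}. Let $\nu'$ be the restriction of $\nu$ to the union of these finitely many sets $E_j(A,\theta,v)$. It is a finite measure.

Let $N$ be a Poisson random measure on $\bR^I\times(0,\infty)$ of intensity $\nu'\times{\rm Leb}$. We call the second coordinate of a point its {\em height}, and we give the points independent symmetric signs. The points of height at most $2$ form a Poisson random measure $\Pi$ of intensity $2\nu'$.

Start with $A_1=I$ and the function $G_0=0$ on $\bR^I$. At step $i$, put $j=k+i-1$, and stop if $\Lambda_j(A_i,\nu)=0$. Otherwise, let $(\theta_i,v_i)$ be the pair fixed for $(A_i,j)$, let $E_i=E_j(A_i,\theta_i,v_i)$, and put
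\[
G_i=G_{i-1}+\xi_i\,\frac{1_{E_i}}{\nu(E_i)}.
\]
Here $\xi_i>0$ is the smallest number for which the graph of $G_i$ meets a point $(x_i,H_i)$ of $N$ not met before. Let $\sigma_i$ be the sign of this point and $(B_i,C_i)$ be the pair attached to $x_i$. We set $A_{i+1}=B_i$ if $\sigma_i=1$, and $A_{i+1}=C_i$ if $\sigma_i=-1$. There are fewer than $|I|$ steps. Sums over $i$ below run over the steps which are performed.

\begin{lemma}
\label{play}
$E\sum_i\theta_i1_{\{H_i\leq2\}}\geq\frac12\big(\Lambda_k(I,\nu)-\eta\big)$.
\end{lemma}

\noindent{\bf Proof:} We have $\theta_i>\Lambda_j(A_i,\nu)-\Lambda_{j+1}(A_{i+1},\nu)-\eta/|I|$. Summing, we get $\sum_i\theta_i\geq\Lambda_k(I,\nu)-\eta$.

The heights of the points over a set $E$ form a Poisson process of rate $\nu'(E)$ with i.i.d. marks. By its lack of memory and induction on $i$, the points not met before step $i$, lowered by $G_{i-1}$, form a copy of $N$ independent of the previous steps (see also Section 4 of \cite{popov-teixeira15}). So, given the previous steps, $x_i$, $\sigma_i$ and $\xi_i$ are independent, $x_i$ has law $\nu(\cdot\cap E_i)/\nu(E_i)$, and $\xi_i$ is exponential of mean $1$.

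Let $\cF_i=\sigma(x_l,\sigma_l;l\leq i)$. The set $E_i$, the number $\theta_i$ and the event that step $i$ is performed are determined by $\cF_{i-1}$, and do not involve the variables $\xi_l$. On this event, since $H_i=G_i(x_i)$ and $\nu(E_i)\geq i$,
\[
E(H_i|\cF_{i-1})=\sum_{l\leq i}\frac{\nu(E_l\cap E_i)}{\nu(E_l)\nu(E_i)}\leq\frac{i}{\nu(E_i)}\leq1.
\]
Hence $P(H_i\leq2|\cF_{i-1})\geq1/2$, and the conclusion follows. $\Box$

\vspace{3mm}

{\bf Proof of Theorem \ref{main5}.a)} Take $k=1$, and let $\hat s$ be the first element of the last set $A_i$. We condition on $N$, so that only the signs are random. The procedure examines them one at a time, and $\hat s$ depends only on the examined signs. So the other points of $\Pi$ contribute $0$ to the conditional mean of $\sum_{\Pi}\sigma x(\hat s)$.

Let $m_i$ be the midpoint of $\max_{C_i}x_i$ and $\min_{B_i}x_i$. Both $m_i$ and $H_i$ are known before $\sigma_i$ is examined, so $\sum_i\sigma_im_i1_{\{H_i\leq2\}}$ has conditional mean $0$. Moreover, $\sigma_i(x_i(\hat s)-m_i)\geq\theta_i/2$, because $\hat s\in A_{i+1}$. It follows that
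\[
E\Big(\max_{s\in I}\sum_\Pi\sigma x(s)\,\Big|\,N\Big)\geq\frac12E\Big(\sum_i\theta_i1_{\{H_i\leq2\}}\,\Big|\,N\Big).
\]
The left side has mean $S(I,2\nu')\leq2S(I,\nu)$. We apply Lemma \ref{play} and let $\eta\downarrow0$. $\Box$

\subsection{A potential and a predictor}

In this subsection, we begin the proof of part b). We split $\nu$ into its restrictions to $\{\omega>\lambda\}$, $\{\delta<\omega\leq\lambda\}$ and $\{\omega\leq\delta\}$, and use \eqref{S-add}. The first piece is covered by the integral in the statement. The contribution of the third tends to $0$ with $\delta$, since the corresponding increments have variance at most $\int_{\{\omega\leq\delta\}}\omega^2d\nu$. The hypothesis of part b) is inherited by restrictions. So, for the rest of this section, {\em we assume that $\nu$ is finite and carried by $\{\omega\leq\lambda\}$}, and we have to prove that $S(I,\nu)\leq C_\beta\lambda$.

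Let $\gamma=(2\beta+1)/4\in(1/2,\beta)$, and put
\[
\kappa=2\int_0^1u^{-1/(2\gamma)}du<\infty, \quad L=(2\kappa)^\gamma, \quad W_j(A)=\sum_{m\geq0}2^{m\gamma}\Lambda_j(A,2^{-m}\nu),
\]
with $W_j(\emptyset)=-\infty$. The potential $W_j(A)$ is non-decreasing in $A$ and non-increasing in $j$. By hypothesis, $W:=W_1(I)\leq C_\beta\lambda$.

\begin{lemma}
\label{cheap}
Let $A\not=\emptyset$, $j\geq1$, $\theta>0$ and $\delta\geq0$. Let $F$ be the set of $x$ for which there exist non-empty $B,C\subset A$ with $\min_Bx-\max_Cx\geq\theta$ and $W_{j+1}(B)\wedge W_{j+1}(C)\geq W_j(A)-\delta$. Then
\[
\nu(F)\leq j\big(1+2(\delta/\theta)^{1/\gamma}\big).
\]
\end{lemma}

\noindent{\bf Proof:} Let $m\geq0$ be the smallest integer with $2^{-m\gamma}\delta<\theta$. Then $2^m\leq1+2(\delta/\theta)^{1/\gamma}$. If $B$ is as in the statement, the series which gives $W_j(A)-W_{j+1}(B)$ has non-negative terms, so its $m$-th term is at most $\delta$. Hence
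\[
\Lambda_{j+1}(B,2^{-m}\nu)\geq v:=\big(\Lambda_j(A,2^{-m}\nu)-2^{-m\gamma}\delta\big)^+,
\]
and the same holds for $C$. Thus $F$ is contained in the set $E_j(A,\theta,v)$ formed with $2^{-m}\nu$. Since $\theta+v>\Lambda_j(A,2^{-m}\nu)$, the pair $(\theta,v)$ is not admissible, and $2^{-m}\nu(F)<j$. $\Box$

\vspace{3mm}

Given that an unknown point $s$ lies in $A$, we predict $x(s)$ by a median for the potential. Precisely, let $f_{j,A}(x)$ be the smallest $a\in\{x(s);s\in A\}$ such that
\[
W_{j+1}(\{s\in A;x(s)>a\})\leq W_{j+1}(\{s\in A;x(s)\leq a\}).
\]
The largest value qualifies, so $f_{j,A}$ is a well-defined Borel function. By minimality, $a=f_{j,A}(x)$ also satisfies
\[
W_{j+1}(\{s\in A;x(s)<a\})\leq W_{j+1}(\{s\in A;x(s)\geq a\}).
\]
For $\zeta=\pm1$ and $\theta>0$, the set which remains after an error of size at least $\theta$ in direction $\zeta$, and the resulting drop of the potential, are
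\[
R_j^\zeta(A,x,\theta)=\{s\in A;\ \zeta(x(s)-f_{j,A}(x))\geq\theta\},
\]
\[
D_j^\zeta(A,x,\theta)=W_j(A)-W_{j+1}\big(R_j^\zeta(A,x,\theta)\big)\in[0,\infty].
\]

\begin{lemma}
\label{drop}
For any $A\not=\emptyset$, $j\geq1$, $\zeta=\pm1$ and $\theta>0$,
\[
\int_0^1\!\!\int\exp\Big\{-\frac L\theta\,D_j^\zeta(A,x,\theta\sqrt u)\Big\}\nu(dx)\,du\leq2j.
\]
\end{lemma}

\noindent{\bf Proof:} Suppose that $D_j^{+1}(A,x,\theta')\leq\delta$. Then $B=R_j^{+1}(A,x,\theta')$ and $C=\{s\in A;x(s)\leq f_{j,A}(x)\}$ are non-empty, $\min_Bx-\max_Cx\geq\theta'$, and $W_{j+1}(C)\geq W_{j+1}(B)\geq W_j(A)-\delta$. The case $\zeta=-1$ is symmetric. We apply Lemma \ref{cheap} with $\theta'=\theta\sqrt u$ and integrate in $u$:
\[
(\nu\times{\rm Leb})\big(D_j^\zeta(A,x,\theta\sqrt u)\leq\delta\big)\leq j\big(1+\kappa(\delta/\theta)^{1/\gamma}\big).
\]
So the integral in the statement is at most $j\int_0^\infty e^{-t}(1+\kappa(t/L)^{1/\gamma})dt$. This is at most $2j$, because $\int_0^\infty e^{-t}t^{1/\gamma}dt\leq2$. $\Box$

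\subsection{Learning the location of the maximum}

In this subsection, we construct successive approximations of the values of the jumps at the location of the maximum, and we show that they use little information.

Let $\onu$ be the product of $\nu$ with the uniform laws on $(0,1)$ and on $\{-1,1\}$. From now on, $\Pi$ is a Poisson random measure of intensity $\onu$, viewed as a finite set of points $y=(x,u,\sigma)$. Let $s^*$ be the first maximizer of $U(s)=\sum_{y\in\Pi}\sigma x(s)$. The marks $u$ are introduced because of the identity
\begin{equation}
\label{marks}
\onu\big(|g(x)|\geq\theta\sqrt u\big)=\int\Big(1\wedge\frac{g^2}{\theta^2}\Big)d\nu,
\end{equation}
which turns a variance into a number of points. We let
\[
K=22 \quad \mbox{and} \quad \theta_k=2^{-k}(2\lambda+W), \quad k\geq0.
\]

The following procedure runs in stages $k=1,2,\ldots$. Its state is a pair $(A,j)$, initially $(I,1)$. During stage $k$, a {\em mistake} is a point $(x,u,\sigma)$ of $\Pi$, not selected before, such that
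\[
|x(s^*)-f_{j,A}(x)|\geq\theta_k\sqrt u.
\]
If there are at least $Kj$ mistakes, we select one of them uniformly at random. We let $\zeta$ be the sign of $x(s^*)-f_{j,A}(x)$, replace the state by $(R_j^\zeta(A,x,\theta_k\sqrt u),j+1)$, and repeat. If there are fewer than $Kj$ mistakes, we go to stage $k+1$. Note that $A$ always contains $s^*$.

A {\em record of depth $k$} is a finite sequence $\tau=(y_i,\zeta_i,k_i)_{i\leq\ell}$, with $y_i=(x_i,u_i,\sigma_i)$, $\zeta_i=\pm1$ and $1\leq k_1\leq\ldots\leq k_\ell\leq k$, such that all the sets
\[
A_1=I, \quad A_{i+1}=R_i^{\zeta_i}(A_i,x_i,\theta_{k_i}\sqrt{u_i})
\]
are non-empty. Its {\em cost} is $c(\tau)=L\sum_{i\leq\ell}D_i/\theta_{k_i}$, where $D_i=W_i(A_i)-W_{i+1}(A_{i+1})$.

Let $\tau_k$ be the record which lists the points selected in the first $k$ stages, with their directions and stages. Let $\ell_k$ be its length and $\Pi_k$ be the set of the other points of $\Pi$. We put $\Delta_k=E\,c(\tau_k)+k$. The drops $D_i$ are non-negative with sum at most $W$, and $\sum_{k\geq k_i}\theta_k=2\theta_{k_i}$. Therefore
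\begin{equation}
\label{budget}
\sum_{k\geq1}\theta_k\Delta_k\leq2LW+2\theta_0\leq C_\beta\lambda.
\end{equation}

The next result says that, at the price $\Delta_k$, we may treat $\tau_k$ and $\Pi_k$ as if they were independent.

\begin{lemma}
\label{info}
Let $\Phi$ be a measurable function such that $E\,e^{\Phi(\tau,\Pi)}\leq1$ for every fixed record $\tau$ of depth $k$, and $\Phi(\tau_k,\Pi_k)$ is integrable. Then
\[
E\big(\Phi(\tau_k,\Pi_k)+\ell_k\big)\leq\Delta_k.
\]
In particular, $E(\ell_k)\leq\Delta_k$.
\end{lemma}

\noindent{\bf Proof:} The $i$-th selection is uniform among at least $Ki$ points. So, for any record $\tau$ of length $\ell$ made of distinct points of $\Pi$,
\[
P(\tau_k=\tau\,|\,\Pi)\leq\frac{1}{K^\ell\,\ell!}.
\]
We sum over such records and apply the Mecke formula \eqref{mecke}, followed by the hypothesis on $\Phi$. This gives
\[
E\,e^{\Phi(\tau_k,\Pi_k)+\ell_k-c(\tau_k)}\leq\sum_{\ell\geq0}\frac{e^\ell}{K^\ell\,\ell!}\sum_{(k_i)}\sum_{(\zeta_i)}\int e^{-c(\tau)}\,\onu(dy_1)\ldots\onu(dy_\ell),
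\]
where the integrand is $0$ if $\tau$ is not a record. We integrate in the order $y_\ell,\ldots,y_1$. By Lemma \ref{drop}, the integral is at most $\prod_{i\leq\ell}(2i)=2^\ell\ell!$. There are $2^\ell$ choices of $(\zeta_i)$ and $\binom{\ell+k-1}{\ell}$ choices of $(k_i)$. As $4e/K\leq1/2$, the right side is at most
\[
\sum_{\ell\geq0}\binom{\ell+k-1}{\ell}\Big(\frac{4e}{K}\Big)^\ell=\Big(1-\frac{4e}{K}\Big)^{-k}\leq2^k.
\]
Since $\ell_k\leq|\Pi|$ and $c(\tau_k)\leq LW/\theta_k$, Jensen's inequality applies and gives the result. $\Box$

\subsection{The upper bound}

In this subsection, we finish the proof by chaining along the stages.

\vspace{3mm}

{\bf Proof of Theorem \ref{main5}.b)} Fix $s_0\in I$ and let $f_0(x)=x(s_0)$. For $k\geq1$, let $f_k=f_{j,A}$, where $(A,j)$ is the state at the end of stage $k$. Then $j=\ell_k+1$, and by the stopping rule,
\begin{equation}
\label{few}
\#\big\{y\in\Pi_k;\ |x(s^*)-f_k(x)|\geq\theta_k\sqrt u\big\}<K(\ell_k+1).
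\end{equation}
The following objects are functions of the record $\tau_k$:
\[
g_k=f_k-f_{k-1}, \quad d_k=g_k1_{\{|g_k|\leq3\theta_k\}}, \quad Q_k=\{y;|g_k(x)|\geq3\theta_k\sqrt u\}, \quad q_k=\onu(Q_k).
\]

{\em Step 1. (variances)} Let $k\geq2$. Since $\theta_k+\theta_{k-1}=3\theta_k$, a point of $\Pi_k\cap Q_k$ is counted in \eqref{few} for $k$ or for $k-1$. So $|\Pi_k\cap Q_k|\leq2K(\ell_k+1)$. For a fixed set $Q$, we have $E\,e^{-|\Pi\cap Q|}=e^{-(1-1/e)\onu(Q)}\leq e^{-\onu(Q)/2}$. Hence Lemma \ref{info} applies to $\Phi=q_k/2-|\Pi_k\cap Q_k|$. Since $\Delta_k\geq1$, it gives
\[
E(q_k)\leq2\Delta_k+4K(E(\ell_k)+1)\leq(8K+2)\Delta_k.
\]
For $k=1$, we have $|g_1|\leq\omega$. By Lemma \ref{cheap} with $A=I$, $j=1$ and $\delta=W\leq\theta_0$, we get $q_1\leq\onu(\omega\geq\theta_0\sqrt u)\leq1+\kappa$.

{\em Step 2. (increments)} We have $\cosh t-1\leq t^2$ for $|t|\leq1$. By \eqref{marks}, for a fixed record,
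\[
E\exp\Big\{\sum_{y\in\Pi}\frac{\sigma d_k(x)}{3\theta_k}\Big\}=\exp\Big\{\int\Big(\cosh\frac{d_k}{3\theta_k}-1\Big)d\nu\Big\}\leq e^{q_k}.
\]
We apply Lemma \ref{info} to $\Phi=(3\theta_k)^{-1}\sum_{y\in\Pi_k}\sigma d_k(x)-q_k$. Each of the $\ell_k$ selected points has $|d_k(x)|\leq3\theta_k$. It follows that
\[
E\sum_{y\in\Pi}\sigma d_k(x)\leq3\theta_k\big(\Delta_k+E(q_k)\big).
\]

{\em Step 3. (remainders)} For $y\in\Pi$, let $\rho(y)=x(s^*)-x(s_0)-\sum_{k\geq1}d_k(x)$. Let $m=m(y)$ be the first $k\geq0$ with $|x(s^*)-f_k(x)|\geq\theta_k$. Then $m\geq1$ because $\omega(x)<\theta_0$, and $d_k(x)=g_k(x)$ for $1\leq k<m$. If $m=\infty$, the series telescopes and $\rho(y)=0$. Otherwise,
\[
|\rho(y)|\leq|x(s^*)-f_{m-1}(x)|+\sum_{k\geq m}3\theta_k\leq8\theta_m.
\]
By \eqref{few}, at most $\ell_k+K(\ell_k+1)$ points have $m(y)=k$. Hence
\[
E\sum_{y\in\Pi}|\rho(y)|\leq8(2K+1)\sum_{k\geq1}\theta_k\Delta_k.
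\]

Finally, $S(I,\nu)=E(U(s^*)-U(s_0))$. By the three steps, this is at most a universal constant times $(1+\kappa)\theta_0+\sum_k\theta_k\Delta_k$. (Sums and expectations can be exchanged, since $|d_k|\leq3\theta_k$ and $E|\Pi|<\infty$.) We conclude by \eqref{budget}. $\Box$

\vspace{3mm}

For small jumps, we will use the theorem in the following form.

\begin{corollary}
\label{small}
Let $\mu$ be a finite measure on $\bD$ carried by $\{\|x\|\leq\e\}$. Suppose that $\Lambda(p\mu)\leq Mp^b$ for all $p\in(0,1]$, where $b>1/2$. Then, with $r=(2b+1)/(4b)<1$,
\[
E\|U^\mu\|\leq C_b\big(\e+M^r\Lambda(\mu)^{1-r}\big)+\Big(\int\|x\|^2\mu(dx)\Big)^{1/2}.
\]
\end{corollary}

\noindent{\bf Proof:} Since $\Lambda(p\mu)\leq\Lambda(\mu)$, we have $\Lambda(p\mu)\leq(Mp^b)^r\Lambda(\mu)^{1-r}$. We apply Theorem \ref{main5}.b) with $\beta=rb>1/2$ and $\lambda=2\e+M^r\Lambda(\mu)^{1-r}$, for which the integral term vanishes. Then we use \eqref{S-norm}. $\Box$

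\section{Construction: proofs of Theorems \ref{main1} and \ref{main2}}
\label{section-construction}

In this section, $\nu$ is $\alpha$-stable. By Lemma \ref{basic}.d), the hypothesis of Theorem \ref{main5}.b) holds with $\beta=1/\alpha>1/2$ and any $\lambda\geq\Lambda(\nu)$, for $\nu$ and for all its restrictions.

\subsection{Bounded sample paths}

{\bf Proof of Theorem \ref{main1}} Let $\omega=\sup_A\omega_A$. By Lemma \ref{basic}.d) and monotone convergence, $\|\omega\|_\alpha\leq\Lambda(\nu)$.

b) The lower bound is Theorem \ref{main5}.a). If $\lambda>\Lambda(\nu)$, then
\[
\int_{\{\omega>\lambda\}}\omega\,d\nu=\frac{\alpha}{\alpha-1}\,\lambda^{1-\alpha}\|\omega\|_\alpha^\alpha\leq\frac{\alpha}{\alpha-1}\,\lambda,
\]
and the upper bound follows from Theorem \ref{main5}.b).

a) Suppose that $\Lambda(\nu)<\lambda<\infty$. Then $\nu(\omega=\infty)=0$ and $\nu(\omega>\lambda)<\infty$. So the jumps with $\omega>\lambda$ are finitely many bounded functions. By Theorem \ref{main5}.b), the sum of the other jumps has an oscillation with finite mean. Hence $U^\nu$ is bounded a.s.

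Conversely, suppose that $U^\nu$ is bounded a.s., and choose $\lambda>0$ with $P(\omega(U^\nu)>\lambda)\leq1/48$. Fix a finite set $A$, and let $\nu'$ be the restriction of $\nu$ to $\{\omega_A\leq\lambda\}$. L\'evy's inequalities \eqref{levy}, applied conditionally on the unsigned jumps, give
\[
1-e^{-\nu(\omega_A>\lambda)}\leq\frac1{24} \quad \mbox{and} \quad P\big(\omega_A(U^{\nu'})>\lambda\big)\leq\frac1{24}.
\]
Thus $\nu(\omega_A>\lambda)<1$, and $S(A,\nu')\leq6\lambda$ by Lemma \ref{HJ}. By Lemma \ref{basic} and Theorem \ref{main5}.a),
\[
\Lambda_1(A,\nu)\leq\lambda+\Lambda_2(A,\nu)\leq\lambda+\Lambda_1(A,\nu')\leq49\lambda.
\]
This bound does not depend on $A$. $\Box$

\subsection{The L\'evy motion}

{\bf Proof of Theorem \ref{main2}} By \eqref{sandwich}, condition \eqref{cond-exist} is equivalent to
\begin{equation}
\label{cond-exist2}
\lim_{\e\downarrow0}\Lambda(\nu^\e)=0.
\end{equation}

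{\em Sufficiency.} By \eqref{cond-exist} and Lemma \ref{basic}.c), $M:=\Lambda(\nu)$ is finite. Let $\sum_i\delta_{(T_i,x_i)}$ be a Poisson random measure on $[0,\infty)\times\bD$ of intensity ${\rm Leb}\times\nu$, and
\[
Z^{(\e)}(t)=\sum_{T_i\leq t}x_i1_{\{\|x_i\|>\e\}}-t\int_{\{\|x\|>\e\}}\chi(x)\,x\,\nu(dx).
\]
The integral is taken pointwise, and belongs to $\bD$ by dominated convergence. So $Z^{(\e)}$ is a c\`adl\`ag function with values in the Banach space $(\bD,\|\cdot\|)$.

Let $0<\e'<\e\leq1$, and let $\mu$ be the restriction of $\nu$ to $\{\e'<\|x\|\leq\e\}$. Let $Y(t)$ be the sum of the jumps in this set up to time $t$, minus its mean. If $\alpha\geq1$, then $Z^{(\e')}-Z^{(\e)}=Y$. If $\alpha<1$, the two sides differ by a drift of norm at most $t\int\|x\|\nu^\e(dx)$, which tends to $0$ with $\e$.

The process $\|Y(t)\|$ is a right-continuous submartingale, and the difference of two independent copies of $Y(1)$ has the law of $U^{2\mu}$. By the inequalities of Doob and Jensen, for any integer $T\geq1$ and $\delta>0$,
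\[
P\Big(\sup_{t\leq T}\|Y(t)\|>\delta\Big)\leq\frac T\delta\,E\|Y(1)\|\leq\frac{2T}{\delta}\,E\|U^\mu\|.
\]
We apply Corollary \ref{small} with $b=1/\alpha$. Since $\Lambda(\mu)\leq\Lambda(\nu^\e)\to0$ and $\int\|x\|^2\nu^\e(dx)\to0$, the right side tends to $0$ as $\e\downarrow0$, uniformly in $\e'$.

By the Borel--Cantelli lemma, there is a sequence $\e_m\downarrow0$ such that, almost surely, $Z^{(\e_m)}(t)$ converges in norm, uniformly for $t$ in compact sets. The limit $Z$ is a c\`adl\`ag function with values in $(\bD,\|\cdot\|)$. Independence and stationarity of the increments are properties of the finite-dimensional distributions in $(t,s)$, so they pass to the limit. Relation \eqref{ch-fn} is the limit of the corresponding formula for $Z^{(\e_m)}$.

{\em Necessity.} Suppose that $Z$ exists. The difference of two independent copies of $Z(1)$ is a random element in $\bD$ with the finite-dimensional distributions of $U^{2\nu}$. Group the jumps of $U^{2\nu}$ according to the sets $\{\|x\|>1\}$ and $\{2^{-m}<\|x\|\leq2^{1-m}\}$, $m\geq1$. This gives a series of independent symmetric random elements in $\bD$, which converges uniformly a.s. by Theorem \ref{ito-nisio}. Its remainders are the processes $U^{2\nu^\e}$ with $\e=2^{-m}$, so their norms tend to $0$ in probability. By Lemma \ref{HJ}, $S(2\nu^\e)\to0$. By Theorem \ref{main5}.a), $\Lambda(\nu^\e)\leq8S(2\nu^\e)$, and \eqref{cond-exist2} follows by monotonicity in $\e$. $\Box$

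\section{Volumes: proof of Theorem \ref{main3}}
\label{section-volumes}

In this section, $\nu$ is $\alpha$-stable with $\alpha\in(1,2)$. Each $V_k$ is the supremum of the same quantities formed with the finite subsets of $I$, by monotone convergence. (In $\bD$, the rational points already give the full volume.) So we may assume that $I$ is finite in Propositions \ref{vol-lower} and \ref{vol-upper}. Since $K(z_1,\ldots,z_k)\subset K(z_1,\ldots,z_i)\times K(z_{i+1},\ldots,z_k)$, we have
\begin{equation}
\label{submult}
V_k^k\leq V_i^i\,V_{k-i}^{k-i} \quad \mbox{for} \ 1\leq i<k.
\end{equation}
In particular, $V_k\leq V_1=\|\omega_I\|_\alpha<\infty$ when $I$ is finite.

\subsection{The lower bound}

\begin{proposition}
\label{vol-lower}
$k^{1-1/\alpha}V_k\leq6S(\nu)$ for all $k\geq1$.
\end{proposition}

\noindent{\bf Proof:} Assume that $V_k>0$. We factor the probability density $V_k^{-\alpha k}(\vol\,K(z_1,\ldots,z_k))^\alpha$ into conditional densities $q_i(z_i)=q_i(z_i|z_1,\ldots,z_{i-1})$ with respect to $\Gamma$. Let $N_1,\ldots,N_k$ be independent Poisson random measures of intensity $\nu_\alpha\times\Gamma$. Successively for $i=1,\ldots,k$, let $(r_i,z_i)$ be the point of $N_i$ which minimizes $r^{-\alpha}/q_i(z)$, and let $\xi_i$ be the minimum. (This way of sampling is used in \cite{li-elgamal18}.)

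On $\{q_i>0\}$, the map $(r,z)\mapsto(r^{-\alpha}/q_i(z),z)$ sends $\nu_\alpha\times\Gamma$ to ${\rm Leb}\times q_i\Gamma$. So, given the past, $z_i$ has density $q_i$ and $\xi_i$ is exponential of mean $1$. The volume is homogeneous of degree one in each function, and therefore
\[
\big(\vol\,K(r_1z_1,\ldots,r_kz_k)\big)^{1/k}=V_k\prod_{i\leq k}\xi_i^{-1/(\alpha k)}.
\]
By Jensen's inequality, the right side has mean at least $V_k$. By Urysohn's inequality \eqref{urysohn},
\[
V_k\leq\frac6k\,E\max_{s\in I}\sum_{i\leq k}g_ir_iz_i(s),
\]
where $(g_i)$ are independent standard normal variables. The last expectation can only increase if we add the other points of $N_1,\ldots,N_k$, with independent normal coefficients. The full sum has the law of $U^{a\nu}$ with $a=kE|g_1|^\alpha\leq k$. So the expectation is at most $k^{1/\alpha}S(\nu)$. $\Box$

\subsection{The upper bound}

In this subsection, we use the construction and the notation of Section \ref{subsection-lower}. Fix $\theta>0$. Let $J$ be a set of points of $\Pi$ and $m\in\bZ^J$. We say that $A\subset I$ {\em shatters} $(J,m)$ if for every $J'\subset J$, there is $s\in A$ with
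\[
x(s)\geq(m_x+1)\theta \ \ \mbox{for} \ x\in J' \quad \mbox{and} \quad x(s)\leq m_x\theta \ \ \mbox{for} \ x\in J\setminus J'.
\]
Let $n_\theta(A)\geq1$ be the number of pairs shattered by $A\not=\emptyset$, including the empty pair.

\begin{lemma}
\label{count}
$E\,\#\{i;\ \theta_i\geq2\theta,\ H_i\leq2\}\leq\log_2E\,n_\theta(I)$.
\end{lemma}

\noindent{\bf Proof:} Consider a step with $\theta_i\geq2\theta$ and $H_i\leq2$. Then $x_i\in\Pi$, and there is an integer $a$ with $\max_{C_i}x_i\leq a\theta<(a+1)\theta\leq\min_{B_i}x_i$. A pair shattered by both $B_i$ and $C_i$ cannot involve $x_i$, since the level of $x_i$ would be both larger and smaller than $a$. Adding $x_i$ to such a pair, with level $a$, gives a pair shattered by $A_i$, but neither by $B_i$ nor by $C_i$. Hence
\[
n_\theta(A_i)\geq n_\theta(B_i)+n_\theta(C_i)\geq2\sqrt{n_\theta(B_i)n_\theta(C_i)}.
\]
Given $N$ and the previous signs, $A_{i+1}$ is $B_i$ or $C_i$ with probability $1/2$. So $\log_2n_\theta(A_i)$ decreases by at least $1$ in conditional mean at such a step, and it never increases. We conclude by summing over $i$ and using Jensen's inequality. $\Box$

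\begin{lemma}
\label{mean-count}
$E\,n_\theta(I)\leq1+\sum_{l\geq1}2^{-l}\big(C_\alpha l^{-1/\alpha}V_l/\theta\big)^{\alpha l}$.
\end{lemma}

\noindent{\bf Proof:} Let $n(x_1,\ldots,x_l)$ be the number of $m\in\bZ^l$ such that $I$ shatters $x_1,\ldots,x_l$ with levels $m$. By \eqref{mecke},
\begin{equation}
\label{first-moment}
E\,n_\theta(I)\leq1+\sum_{l\geq1}\frac{2^l}{l!}\int n(x_1,\ldots,x_l)\,\nu(dx_1)\ldots\nu(dx_l).
\end{equation}
For each such $m$, the cube $\prod_i[m_i\theta,(m_i+1)\theta]$ lies in $K(x_1,\ldots,x_l)$. Indeed, by the definition of shattering, the maximum of any linear form on the latter set is at least its maximum on the cube.

Fix $z_1,\ldots,z_l$ and write $K=K(z_1,\ldots,z_l)$. We may assume that $\vol\,K>0$. Let $\mathcal H$ be the compact convex set of $h\in[0,\infty)^l$ such that $K$ contains a translate of $\prod_i[0,h_i]$. The cubes above have disjoint interiors. So, with $h_i=\theta/r_i$,
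\[
n(r_1z_1,\ldots,r_lz_l)\leq1_{\mathcal H}(h)\,\frac{\vol\,K}{h_1\cdots h_l}.
\]
Let $h^*$ maximize $h_1\cdots h_l$ on $\mathcal H$. Then $0<h_1^*\cdots h_l^*\leq\vol\,K$, and by convexity, $\sum_ih_i/h_i^*\leq l$ on $\mathcal H$. Hence $1_{\mathcal H}(h)\leq\exp(l-\sum_ih_i/h_i^*)$. The measure $\nu_\alpha(dr_i)$ becomes $\alpha\theta^{-\alpha}h_i^{\alpha-1}dh_i$. Since $\alpha>1$, we obtain
\begin{align*}
\int n(r_1z_1,\ldots,r_lz_l)\prod_i\nu_\alpha(dr_i)&\leq(e\alpha\theta^{-\alpha})^l\,\vol\,K\,\prod_i\int_0^\infty h^{\alpha-2}e^{-h/h_i^*}dh\\
&\leq(C_\alpha\theta^{-\alpha})^l(\vol\,K)^\alpha.
\end{align*}
We integrate in $z_1,\ldots,z_l$, insert the result in \eqref{first-moment}, and use $l!\geq(l/e)^l$. $\Box$

\begin{proposition}
\label{vol-upper}
Let $\psi(\theta)$ be the logarithm in base $2$ of the bound in Lemma \ref{mean-count}. Then, for all $k\geq1$,
\[
\Lambda_k(\nu)\leq4\int_0^{k^{-1/\alpha}V_1}\psi(\theta)\,d\theta, \quad \mbox{and} \quad \int_0^\infty\psi(\theta)\,d\theta\leq C_\alpha\sum_{l\geq1}l^{-1/\alpha}V_l.
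\]
\end{proposition}

\noindent{\bf Proof:} In the game started at round $k$, we have $k\leq\nu(E_i)\leq(V_1/\theta_i)^\alpha$, so $\theta_i\leq k^{-1/\alpha}V_1$. Hence
\[
\sum_i\theta_i1_{\{H_i\leq2\}}=2\int_0^{k^{-1/\alpha}V_1}\#\{i;\ \theta_i\geq2\theta,\ H_i\leq2\}\,d\theta.
\]
The first inequality follows from Lemmas \ref{play}, \ref{count} and \ref{mean-count}, letting $\eta\downarrow0$.

For the second, let $b_n$ be the maximum of $C_\alpha l^{-1/\alpha}V_l$ over $2^n\leq l<2^{n+1}$, and let $t_n=(b_n/\theta)^{\alpha2^n}$. The terms of the series in Lemma \ref{mean-count} with $l$ in this range add up to at most $t_n\vee t_n^2\leq(1+t_n)^2-1$. Thus $\psi(\theta)\leq2\sum_{n\geq0}\log_2(1+t_n)$. For $q>1$, we have $\int_0^\infty\log(1+\theta^{-q})d\theta\leq\log2+q+(q-1)^{-1}$. Therefore
\[
\int_0^\infty\psi(\theta)\,d\theta\leq C_\alpha\sum_{n\geq0}2^nb_n.
\]
By \eqref{submult} and the inequality between the geometric and arithmetic means, $lV_l\leq iV_i+(l-i)V_{l-i}$. Summing over $i$, we get $l^2V_l\leq2\sum_{i\leq l}iV_i$. Consequently,
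\[
\sum_{n\geq0}2^nb_n\leq C_\alpha\sum_{n\geq0}2^{-n(1+1/\alpha)}\sum_{i<2^{n+1}}iV_i\leq C_\alpha\sum_{i\geq1}i^{-1/\alpha}V_i. \qquad \Box
\]

{\bf Proof of Theorem \ref{main3}} Part a) follows from Propositions \ref{vol-lower} and \ref{vol-upper} and Theorem \ref{main1}.b). For part b), if the series converges, then $\psi$ is integrable. So $\Lambda_k(\nu)\to0$, and Theorem \ref{main2} applies. Conversely, if the motion exists, then $U^\nu$ is bounded on the rational points. By Theorem \ref{main1}, its supremum over these points has finite mean, and we apply part a). $\Box$

\section{Approximation: proof of Theorem \ref{main4}}
\label{section-approximation}

In this section, we apply Theorem \ref{main5} to sums of i.i.d. random functions $(Y_i)_{i\geq1}$. Let $Q$ be their law and $r_n=E\|\sum_{i\leq n}\sigma_iY_i\|$. The sequence $(r_n)$ is non-decreasing and subadditive, and $E\|U^{nQ}\|=E(r_N)$, where $N$ is a Poisson variable of mean $n$. Since $P(N\geq n)\geq1/2$ and $E\lceil N/n\rceil\leq2$,
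\begin{equation}
\label{poissonize}
\frac12r_n\leq E\|U^{nQ}\|\leq2r_n.
\end{equation}
If $(Y_i')$ is an independent copy of $(Y_i)$, then by Jensen's inequality,
\begin{equation}
\label{symmetrize}
E\Big\|\sum_{i\leq n}\big(Y_i-E(Y_i)\big)\Big\|\leq2r_n, \qquad r_n\leq E\Big\|\sum_{i\leq n}(Y_i-Y_i')\Big\|+\big(nE\|Y_1\|^2\big)^{1/2}.
\end{equation}

\subsection{Negligibility of the small summands}

{\bf Proof of Theorem \ref{main4}} Let $Y_i$ be as in \eqref{AN}. We call a non-negative quantity depending on $n$ and $\e$ {\em negligible} if its $\limsup$ in $n$ tends to $0$ as $\e\downarrow0$. By \eqref{RV} and Karamata's theorem, $nE\|Y_1\|^2=\int\|x\|^2\mu_n^\e(dx)$ is negligible.

{\em Step 1.} We show that \eqref{AN} holds for all $\delta,T$ if and only if $E\|U^{\mu_n^\e}\|$ is negligible. By \eqref{poissonize}, we may replace this quantity by $r_n$. By \eqref{symmetrize}, the probabilities in \eqref{AN} are at most $2\lceil T\rceil r_n/\delta$, which gives one implication. Conversely, \eqref{AN} implies that $P(\|\sum_{i\leq n}(Y_i-Y_i')\|>2\delta)$ is negligible for every $\delta>0$. The summands are symmetric, with norm at most $2\e$. By Lemma \ref{HJ} and \eqref{symmetrize}, $r_n$ is negligible.

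{\em Step 2.} We have $\sup_n\mu_n(\|x\|>\e)<\infty$ for each $\e>0$. By \eqref{sandwich}, condition \eqref{cond-approx} holds if and only if $\Lambda(\mu_n^\e)$ is negligible. Since $\Lambda(\mu_n^\e)\leq8E\|U^{\mu_n^\e}\|$, Step 1 shows that \eqref{AN} implies \eqref{cond-approx}.

{\em Step 3.} Suppose that \eqref{cond-approx} holds, and fix $b\in(1/2,1/\alpha)$. By Steps 1 and 2 and Corollary \ref{small}, it is enough to find $M$ such that
\begin{equation}
\label{growth}
\Lambda(p\mu_n)\leq Mp^b \quad \mbox{for all} \ n\geq1, \ p\in(0,1].
\end{equation}
There is $k$ such that $\Lambda_{k+1}(\mu_m)\leq1$ for large $m$. By \eqref{RV}, there is $b_0$ such that $\mu_m(2\|x\|>b_0)<1$ for large $m$. Let $P_X$ be the law of $X$. By Lemma \ref{basic}, $\Lambda(mP_X)=a_m\Lambda(\mu_m)\leq(kb_0+1)a_m$ for large $m$. By monotonicity, $\Lambda(mP_X)\leq M_1a_m$ for all $m\geq1$ and some $M_1$.

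The sequence $(a_n)$ is regularly varying of index $1/\alpha$. By Potter's bounds, $a_m/a_n\leq M_2(m/n)^b$ for all $1\leq m\leq n$ and some $M_2$. If $pn<1$, then $p\mu_n$ has mass less than $1$, and $\Lambda(p\mu_n)=0$. Otherwise, let $m=\lceil pn\rceil\leq2pn$. Then
\[
\Lambda(p\mu_n)\leq a_n^{-1}\Lambda(mP_X)\leq M_1M_2(2p)^b,
\]
which proves \eqref{growth}. $\Box$

\subsection{Rates in the uniform law of large numbers}

For a fixed distribution, the uniform law of large numbers was characterized by shattering in \cite{talagrand87}. The next result characterizes its polynomial rates.

\begin{corollary}
Let $I$ be countable, let $(Y_i)_{i\geq1}$ be i.i.d. with law $Q$ on $[-1,1]^I$, and let $b\in(1/2,1]$. Then
\[
E\sup_{s\in I}\Big|\sum_{i\leq n}\big(Y_i(s)-E(Y_i(s))\big)\Big|=O(n^b) \quad \mbox{if and only if} \quad \Lambda(nQ)=O(n^b).
\]
The same holds with $o(n^b)$ on both sides.
\end{corollary}

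\noindent{\bf Proof:} By \eqref{poissonize}, \eqref{symmetrize} and \eqref{S-norm}, the expectation and $S(nQ)$ bound each other up to constant factors and terms of order $\sqrt n$. One implication is then Theorem \ref{main5}.a). For the other, fix $\beta\in(1/2,b)$. Since $\Lambda(mQ)=0$ for $m<1$, Theorem \ref{main5}.b) applies to $nQ$ with
\[
\lambda=2+\sup_{m\in[1,n]}(n/m)^\beta\Lambda(mQ),
\]
and the integral term vanishes. If $\Lambda(mQ)\leq\delta m^b$ for all large $m$, then $\lambda\leq\delta n^b+O(n^\beta)$. $\Box$

\section{Examples}
\label{section-examples}

In this section, we give one example in which the motion does not exist, and a class of examples in which it does. In both, $\alpha\in(1,2)$.

\begin{example}
\label{ex-counter}
{\rm This is the classical obstruction caused by a copy of $\ell^1$, seen through the game. For $s$ in the Cantor set, with ternary digits $s_n\in\{0,2\}$, let $z_n(s)=1/2+s_n/4$. We extend $z_n$ linearly over the gaps. Then $z_n\in\SD$ is continuous and $z_n\geq1/2$. Let $\Gamma=\sum_nw_n\delta_{z_n}$, where $(w_n)$ is non-increasing with sum $1$. The functions $z_n$ have neither zeros nor discontinuities, so Assumptions A and B of \cite{balan-saidani18} hold.

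Let $A$ be a finite set on which $(z_1,\ldots,z_N)$ takes all values in $\{1/2,1\}^N$. In each round, the first player announces $l=1/2$ and $u=1$ at those $z_n$, $n\leq N$, which have not been picked yet, and $l=u$ elsewhere. This is allowed, since the remaining functions still take all patterns of values on the current set. Letting $N\to\infty$, we get
\[
\Lambda(\nu)\geq\frac12\sum_{j\geq1}\Big(\frac1j\sum_{n\geq j}w_n\Big)^{1/\alpha}.
\]
If $w_n$ is proportional to $n^{-\alpha}$, the $j$-th term is of order $1/j$. So $\Lambda(\nu)=\infty$, and there is no $\bD$-valued $\alpha$-stable L\'evy motion corresponding to $\nu$.}
\end{example}

\begin{example}
{\rm For $p\geq1$, let $\|z\|_{(p)}=\sup(\sum_i|z(s_i)-z(s_{i-1})|^p)^{1/p}$, the supremum being over all partitions of $[0,1]$. Let $\Gamma$ be a finite measure on $\SD$. We claim that the motion exists if
\[
\int\|z\|_{(p)}^\alpha\,\Gamma(dz)<\infty \quad \mbox{for some} \ p<\infty.
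\]
No relation between $p$ and $\alpha$ is required, and fixed discontinuities are allowed.

Suppose first that $\|z_i\|_{(p)}\leq1$ for $i\leq k$. Follow the curve $s\mapsto(z_1(s),\ldots,z_k(s))$, marking its initial point, and then a new point each time a coordinate has moved by more than $k^{-1/2}$ since the last mark. There are at most $m=1+k^{1+p/2}$ marks, all within Euclidean distance $\sqrt k$ of the first. Every point of the curve is within $k^{-1/2}$ of a mark in each coordinate. So the Gaussian expectation in \eqref{urysohn} is at most $\sqrt{2k\log m}+\sqrt k$. By homogeneity of the volume in each $z_i$,
\[
V_k\leq C_p\sqrt{\frac{\log(2k)}{k}}\,\Big(\int\|z\|_{(p)}^\alpha\,\Gamma(dz)\Big)^{1/\alpha}.
\]
Since $1/\alpha+1/2>1$, the claim follows from Theorem \ref{main3}.b).}
\end{example}

\appendix

\section{Results quoted from the literature}
\label{appendixA}

In this section, we state the known results used above.

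If $\Pi$ is a Poisson random measure of finite intensity $\mu$ and $F\geq0$ is measurable, the Mecke formula (Chapter 4 of \cite{last-penrose18}) reads
\begin{equation}
\label{mecke}
E\sum F\big(y_1,\ldots,y_\ell,\Pi\setminus\{y_1,\ldots,y_\ell\}\big)=\int E\,F(y_1,\ldots,y_\ell,\Pi)\,\mu(dy_1)\ldots\mu(dy_\ell),
\end{equation}
where the sum is over ordered $\ell$-tuples of distinct points of $\Pi$.

Urysohn's inequality says that Euclidean balls have the smallest mean width among convex bodies of given volume. Let $g$ be a standard normal vector in $\bR^k$. The unit ball has volume at most $(2\pi e/k)^{k/2}$, and $E|g|\geq\sqrt{2k/\pi}$. So, for any bounded convex set $K\subset\bR^k$,
\begin{equation}
\label{urysohn}
(\vol\,K)^{1/k}\leq\frac6k\,E\sup_{y\in K}\,g\cdot y.
\end{equation}

Let $(Y_i)$ be independent symmetric random vectors with sum $Y$, and let $|\cdot|$ be a seminorm. L\'evy's inequalities (Proposition 2.3 of \cite{ledoux-talagrand91}) give
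\begin{equation}
\label{levy}
P\big(\sup_i|Y_i|>t\big)\leq2P(|Y|>t) \quad \mbox{and} \quad P\Big(\Big|\sum_{i\in J}Y_i\Big|>t\Big)\leq2P(|Y|>t)
\end{equation}
for any set $J$ of indices. The next result is Hoffmann-J{\o}rgensen's inequality.

\begin{lemma}
\label{HJ}
Let $|\cdot|$ be a seminorm on $\bR^d$, or the supremum norm on $\bD$. Let $Y$ be a finite sum of independent symmetric terms with $|Y_i|\leq\e$, or let $Y=U^\mu$ with $\mu$ carried by $\{|x|\leq\e\}$. If $P(|Y|>t)\leq1/24$, then $E|Y|\leq6(\e+t)$.
\end{lemma}

\noindent{\bf Proof:} The case of $\bD$ follows from that of $\bR^d$ by monotone convergence. For finite sums, Proposition 6.8 of \cite{ledoux-talagrand91} gives $E|Y|\leq6E\max_i|Y_i|+6t$. We apply this to $U^\mu$, written as the sum of the $n$ increments of the associated L\'evy process over intervals of length $1/n$. As $n\to\infty$, $\max_i|Y_i|$ tends to the largest jump, which is at most $\e$. It is dominated by twice the supremum of the seminorm of the process on $[0,1]$, which is integrable because the jumps are bounded. $\Box$

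\begin{theorem}[Theorem 2.1.(i) of \cite{basse-rosinski13}]
\label{ito-nisio}
Consider a series of independent symmetric random elements in $\bD$. If the finite-dimensional distributions of its partial sums converge to those of a random element in $\bD$, then the series converges uniformly on $[0,1]$, almost surely.
\end{theorem}

\end{document}
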